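# A cycle-theoretic proof of the motivic Fundamental Lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forey, Loeser and Wyss lifted Ngô's Geometric Stabilization and the Langlands–Shelstad Fundamental Lemma to identities of virtual motives. We give a short proof by intersection theory. Modulo algebraic equivalence, the $\kappa$-part of the intersection form along a Hitchin fibre is governed by one number, which vanishes when the components of the fibre move. The nilpotence theorem of Voevodsky and Voisin then replaces both the decomposition theorem and $p$-adic integration. We obtain Geometric Stabilization as an isomorphism of relative Chow motives.

## 1. Introduction

### Known results

Ngô [N] deduced the Fundamental Lemma from Geometric Stabilization, which he proved with the decomposition theorem and his support theorem. Groechenig, Wyss and Ziegler [GWZ] gave a second proof by $p$-adic integration. Forey, Loeser and Wyss proved motivic versions, of a kind conjectured by Hales [FLW, Theorems 4.9.1, 4.9.2, 6.1.1]. They also asked for a non-virtual version.

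To my knowledge, theirs is the only proof of the motivic statements. It compares motivic integrals on the Hitchin spaces of a group and its Langlands dual. It requires:

- an orbifold volume formula;
- a description of inertia stacks by gerbe-twisted coendoscopic Higgs bundles;
- Donagi–Pantev duality and Grothendieck's pairing on Néron models;
- Tate duality results of [GWZ], transferred through a first-order encoding of the geometry.

Related non-virtual results are known in type A [HPL, MSY].

### Statements

Let $k$ be a field of characteristic zero. Motives lie in Ayoub's category $\mathrm{DA}(-,\Lambda)$ [Ay], where $\Lambda$ is a field of characteristic zero containing all roots of unity. Put $\mathbb L=\Lambda(-1)[-2]$.

Let $X$ be a smooth projective geometrically connected curve of genus $g$, with a point $\infty\in X(k)$. Let $D$ be the square of a line bundle on $X$. Let $G$ be a quasi-split reductive group over $X$, with dual group $\hat G$. Let $H$ be the endoscopic group attached to a datum $(\kappa,\rho_\kappa)$, with $\rho_\kappa$ trivialized at $\infty$.

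Write $M_G\to S_G$ for the Hitchin fibration over Ngô's base $\tilde{\mathcal A}^{\rm ani}$, and $S_H\subset S_G$ for the endoscopic locus (see §4). With $\Phi,\Phi_H$ the root systems, put $r=\frac12(|\Phi|-|\Phi_H|)\deg D$. A subscript $\kappa$ denotes the $\kappa$-part of a motive, and a subscript $1$ the stable part.

**Theorem A.** *If $\deg D>2g-2$, there are isomorphisms of relative Chow motives*
$$h(M_G)_\kappa|_{S_H}\cong h(M_H)_1\otimes\mathbb L^r,\qquad h(M_G)_1\cong h(M_{\hat G})_1 .$$

**Theorem B** (motivic Geometric Stabilization). *For every $D$, the virtual motives defined in [FLW] satisfy*
$$\chi_{\rm Psf}(M_G|_{S_H},\kappa)=\mathbb L^r\chi_{\rm Psf}(M_H,\mathrm{stab}),\qquad \chi_{\rm Psf}(M_G,\mathrm{stab})=\chi_{\rm Psf}(M_{\hat G},\mathrm{stab}).$$

In [FLW] the first identity is written with $\hat H$ in place of $H$, which is equivalent by the second. The exponent $r$ is half the difference of the expected dimensions of $M_G$ and $M_H$.

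For the local statement, let $G$ be quasi-split over $k$, with an endoscopic group $H$ over $k$. Let $a_H$ be a $k((t))$-point of the Chevalley base of $H$ whose image $a$ in that of $G$ is regular semisimple. Let $r(a_H)$ be half the difference of the valuations of the two discriminants.

**Theorem C** (motivic Fundamental Lemma). *There is a connected commutative algebraic group $A$ over $k$ such that the motivic orbital integrals satisfy*
$$[A]\,O^\kappa_a=[A]\,\mathbb L^{r(a_H)}\,O^{\rm stab}_{a_H}.$$

### What is new

Theorems B and C are the main theorems of [FLW]. Theorem A, the support theorem for Chow motives behind it (Theorem 3.1), and the proof of that support theorem are new.

We use none of the four ingredients listed above. We also use no perverse sheaves, no result of [FLW] or [GWZ], and no form of the classical Fundamental Lemma. From [N] we take only the basic geometry of the Hitchin fibration, which [FLW] also needs. The whole difficulty is dealt with in §3. Sections 5 and 6 translate Theorem A into the language of [FLW], and §6 follows Ngô's local–global strategy.

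The framework of §3 is Ngô's. The idea that intersection forms control supports is due to de Cataldo and Migliorini [dCM]. Extending isomorphisms of Chow motives modulo a nil ideal is in the spirit of Wildeshaus [W].

## 2. Correspondences and nilpotence

A *stack* is a separated Deligne–Mumford stack of finite type. Varieties are allowed to be algebraic spaces. Chow groups [F, Vi] have coefficients in $\Lambda$, and $\sim$ denotes algebraic equivalence.

For a smooth stack $V$ with a proper map $f:V\to S$, put $h(V)=f_*\Lambda$. Then
$$\operatorname{Hom}(h(V)\otimes\mathbb L^m,h(V'))=\mathrm{CH}_{\dim V'-m}(V\times_SV'),$$
and composition is composition of correspondences. See [CH, J], and [Kh] for the formalism on stacks.

By the localization sequence, a morphism over an open set $U\subset S$ extends to $S$. A morphism that vanishes over $U$ is *supported on* $S\setminus U$, meaning that it comes from a cycle lying over that set. Correspondences with disjoint supports compose to zero. Hence an endomorphism that is nilpotent over two open sets is nilpotent over their union.

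We use two forms of nilpotence, both over an algebraically closed field.

**(N1)** [Voe, Voi] *If $Y$ is smooth and proper, an endomorphism of $h(Y)$ that is algebraically equivalent to zero is nilpotent.*

This holds for stacks too, because $h(Y)$ is a summand of the motive of a smooth projective variety covering $Y$.

**(N2)** *If a connected algebraic group $Q$ acts on a variety $V$, then a zero-cycle $z$ of degree zero on $Q$ acts nilpotently on the motive with compact supports $h_c(V)$.*

Indeed, $z$ acts through its class in the homological motive of $Q$. This class comes from a smooth connected curve, so it factors through the $1$-motive of a semiabelian variety. High symmetric powers of that motive vanish [AEH]. Since $z^{\otimes n}$ is symmetric, it vanishes for large $n$.

## 3. A support theorem for Chow motives

Let $S$ be a smooth equidimensional variety. We make four assumptions.

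- **(A1)** $M$ is a smooth stack, proper over $S$.
- **(A2)** $P\to S$ is a smooth commutative group stack of relative dimension $d$. It is open in $M$ and dense in every fibre, and translation extends to an action on $M$.
- **(A3)** A lattice $\mathbb X$ maps to $P(S)$ and surjects onto $\pi_0(P_s)$ for every geometric point $s$.

For $\eta\in S$, let $A_\eta$ be the abelian quotient in Chevalley's decomposition of the coarse group of $P_\eta^0$. Put $\delta_\eta=d-\dim A_\eta$ and $c_\eta=\operatorname{codim}\overline{\{\eta\}}$.

- **(A4)** $c_\eta\ge\delta_\eta$ for every $\eta$.

The group ring $\Lambda[\mathbb X]$ maps to $\mathcal R=\operatorname{End}h(M)$. For a character $\kappa$ of $\mathbb X$, let $S_\kappa$ be the set of points where $\kappa$ factors through $\pi_0(P_s)$. It is closed, because $P^0$ is open in $P$.

**Theorem 3.1.**

1. *$h(M)$ is a finite sum of generalized eigenspaces $h(M)_\kappa$ for $\mathbb X$, and $h(M)_\kappa$ vanishes outside $S_\kappa$.*
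2. *An endomorphism of $h(M)_\kappa$ that vanishes near the generic points of $S_\kappa$ is nilpotent.*
3. *Near a generic point $\eta$ of $S_\kappa$ we have $h(M)_\kappa\cong h(A_\eta)\otimes\mathbb L^{c_\eta}$, where $A_\eta$ is spread out over an open subset of $\overline{\{\eta\}}$.*

### 3.1. Reduction to a closed point

Fix $\eta\in S$. Lift a transcendence basis of $k(\eta)$ to $\mathcal O_{S,\eta}$, and let $k_1$ be the subfield it generates. Then $\eta$ is a closed point of a smooth $k_1$-variety of dimension $c_\eta$, which is a limit of open neighbourhoods of $\eta$ in $S$. Chow groups commute with such limits, and extension of scalars to $\bar k_1$ is injective on them.

So, to prove nilpotence near $\eta$, we may assume that *$k$ is algebraically closed, $\eta=s$ is a closed point, and $\dim S=c\ge\delta=\delta_s$*. A generic point of $S_\kappa$ becomes an isolated point, and conversely. We assume this throughout §3.2.

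### 3.2. The intersection form along a fibre

Put $Q=P_s^0$ and $A=A_s$. If $Q$ acts on $V$, call a class $\gamma\in\mathrm{CH}(V)$ *invariant* if its pullbacks to $Q\times V$ by the action and by the projection agree.

**Lemma 3.2.** *Let $V$ be a smooth stack with a $Q$-action and an equivariant map to $A$. Let $V_0$ be the fibre over $0$. If $\gamma$ is invariant and $\gamma|_{V_0}\sim0$, then $\gamma\sim0$.*

*Proof.* The action map $p:Q\times V_0\to V$ is a base change of $Q\to A$. Up to a gerbe, which does not change Chow groups, $p$ is therefore a torsor under a product of copies of $\mathbb G_a$ and $\mathbb G_m$. The associated line bundles come from $\operatorname{Pic}^0(A)$, since they define extensions of $A$.

Thus $p^*$ is surjective, also after taking the product with a curve. Its kernel is generated by first Chern classes that are $\sim0$. It follows that $p^*$ is injective modulo algebraic equivalence. By invariance, $p^*\gamma$ is the pullback of $\gamma|_{V_0}$, so $p^*\gamma\sim 0$. ∎

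Let $Y$ be the functorial resolution of the closure of $Q$ in $M_s$, and let $\pi:Y\to M$ be the natural map. The action of $Q$ lifts to $Y$. By Weil's extension theorem, $Q\to A$ extends to an equivariant map $q:Y\to A$.

Choose a closed orbit $j:B\to Y$. Its coarse space is a proper quotient of $Q$ mapping to $A$, so it equals $A$. Let $\theta$ be the multiple of the correspondence $j_*j^*$ such that
$$q_*\theta q^*=1.\qquad\text{Then also}\qquad \theta q^*q_*\theta=\theta. \tag{1}$$
As a cycle, $\theta$ is a multiple of the diagonal copy of $B$ in $Y\times Y$.

By (A2), $\mathrm{CH}_d(M_s)=\Lambda[\pi_0(P_s)]$. Define a linear form $m$ on this space by
$$q_*\pi^*z=m(z)[A]\quad\text{if }c=\delta,\qquad\qquad m=0\quad\text{if }c>\delta .$$
For $x\in\Lambda[\mathbb X]$, write $m(x)$ for the value of $m$ on the image $x\pi_*[Y]$ of $x$.

**Lemma 3.3.** *For all $x\in\Lambda[\mathbb X]$ we have $\pi^*x\pi_*\sim m(x)\theta$.*

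*Proof.* We may take $x=\lambda\in\mathbb X$. Then $\gamma=\pi^*\lambda\pi_*\in \mathrm{CH}^{d+c}(Y\times Y)$ is the pullback of the diagonal of $M$ under $\lambda\pi\times\pi$.

We first show that $\gamma$ is invariant for the diagonal action. Consider the two maps $Q\times Y\times Y\to M\times M$ sending $(u,y,y')$ to
$$(\lambda\pi y,\ \pi y')\qquad\text{and}\qquad(u\lambda\pi y,\ u\pi y').$$
The pullback of the class of the diagonal depends only on the inverse image of the diagonal and on the Chern classes of $T_M$ there ([F, Proposition 6.1(a)], [Vi]). The two inverse images are the same. The two pullbacks of $T_M$ agree in $K$-theory, because the action and the projection $P\times_SM\to M$ are both smooth with relative tangent bundle $T_{P/S}$. So $\gamma$ is invariant. So is $\theta$, because it is a multiple of a $Q$-stable substack.

Now apply Lemma 3.2 to $V=Y\times Y$, mapped to $A$ through the second factor. The fibre $V_0$ is proper of dimension $d+\delta$. It is connected, because $Q\times V_0\to V$ is smooth with connected fibres.

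If $c>\delta$, then $\gamma|_{V_0}=0$ for dimension reasons. If $c=\delta$, then $\gamma|_{V_0}$ and $\theta|_{V_0}$ are zero-cycles of degrees $m(\lambda)$ and $1$. Hence $(\gamma-m(\lambda)\theta)|_{V_0}\sim0$. ∎

For $s\in S_\kappa$, put $z_s=\sum_{E\in\pi_0(P_s)}\kappa(E)^{-1}[\bar E]$.

**Lemma 3.4.** *If $s$ is not isolated in $S_\kappa$, then $m(z_s)=0$.*

*Proof.* Choose a nonconstant map from a smooth connected curve $C$ to $S_\kappa$ passing through $s$. The open sets $\lambda P_C^0$ cover $P_C$. Giving $\lambda P^0_C$ the weight $\kappa(\lambda)^{-1}$ is consistent on overlaps, since $C$ maps to $S_\kappa$.

The closure of this weighted cycle in $M_C$ has fibre $z_{s'}$ over each point $s'$, by (A2). So $z_s\sim z_{s'}$ in $M$ for some $s'\ne s$. Since $z_{s'}$ is disjoint from $M_s$, we get $\pi^*z_s\sim0$. ∎

**Lemma 3.5.** *Let $w\in\mathcal R$ satisfy $\pi^*\lambda w\mu\pi_*\sim0$ for all $\lambda,\mu\in\mathbb X$. If $u\in\mathcal R$ is supported at $s$, then $wu$ is nilpotent.*

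*Proof.* By (A3), finitely many maps $\lambda\pi$ together give a proper surjection $\tilde\pi:\coprod Y\to M_s$. Cycles on $M_s\times M_s$ lift along $\tilde\pi\times\tilde\pi$, so $u=\tilde\pi_*v\tilde\pi^*$ for some $v$. Then
$$(wu)^{n+1}=w\tilde\pi_*\,(v\,\tilde\pi^*w\tilde\pi_*)^n\,v\tilde\pi^* .$$
Since $\tilde\pi^*w\tilde\pi_*\sim0$, this vanishes for large $n$ by (N1). ∎

### 3.3. Proof of Theorem 3.1

We first prove a nilpotence criterion.

$(*)$ *Let $x\in\Lambda[\mathbb X]$ and $y\in x\mathcal R$. Suppose that at each point $\eta$, either $y$ vanishes near $\eta$, or $m(\lambda x)=0$ for all $\lambda\in\mathbb X$. Then $y$ is nilpotent.*

Let $U$ be the largest open set over which $y$ is nilpotent. Suppose that $\eta$ is a generic point of $S\setminus U$. After the reduction of §3.1 and shrinking $S$, some power $y^n$ is supported at $s$. Then $y^{n+1}=xu$ with $u$ supported at $s$. By Lemmas 3.3 and 3.5, $y$ is nilpotent near $\eta$. This contradiction proves $(*)$.

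*Part 1.* Let $N$ kill all the groups $\pi_0(P_s)$. Let $\mathfrak a\subset\Lambda[\mathbb X]$ be the ideal generated by the elements $\lambda^N-1$. These are nilpotent in $\mathcal R$ by $(*)$, so some $\mathfrak a^n$ acts by zero.

The ring $\Lambda[\mathbb X]/\mathfrak a^n$ is a product of local rings indexed by the characters $\kappa$ of $\mathbb X/N$. This gives the decomposition. Let $e\in\Lambda[\mathbb X]$ lift the idempotent of $\kappa$. Its image in $\Lambda[\pi_0(P_s)]$ is zero if $s\notin S_\kappa$, and is a nonzero multiple of $z_s$ otherwise. Outside $S_\kappa$, the idempotent $e\in\mathcal R$ is therefore nilpotent by $(*)$, hence zero.

*Part 2.* We have $m(\lambda e)=\kappa(\lambda)m(e)$. By Lemma 3.4, this vanishes except at generic points of $S_\kappa$. Apply $(*)$ with $x=e$.

*Part 3.* Reduce as in §3.1, and shrink $S$ so that $S_\kappa=\{s\}$. Then $e$ is supported at $s$. It is nonzero, because it acts nontrivially on $\mathrm{CH}_d(M_s)$. If $m(e)$ were zero, $e=e\cdot e$ would be nilpotent by Lemmas 3.3 and 3.5. So $m(e)\ne0$ and $c=\delta$. Put
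$$\alpha=e\pi_*q^*:h(A)\otimes\mathbb L^c\to h(M)_\kappa,\qquad \beta=m(e)^{-1}q_*\pi^*e .$$
Lemma 3.3 and (1) give $\beta\alpha\sim1$. So $\beta\alpha-1$ is nilpotent by (N1). For $w=e-\alpha\beta$ they give
$$\pi^*\lambda w\mu\pi_*\sim\kappa(\lambda\mu)\,m(e)\,(\theta-\theta q^*q_*\theta)=0 .$$
As $w$ is supported at $s$, it is nilpotent by Lemma 3.5.

The objects $Y,\pi,q$ are already defined over $k(\eta)$. So $\alpha$ and $\beta$ are defined near $\eta$ in the original $S$, and both composites are invertible there. ∎

## 4. The Hitchin fibration: proof of Theorem A

Let $\mathbb X$ be the cocharacter lattice of the split form of $G$, of rank $\ell$. Put $\mathfrak t=\mathbb X\otimes k$, and let $W$ be the Weyl group. Write $\chi:\mathfrak g\to\mathfrak c$ for the Chevalley map, $\varepsilon$ for the Kostant section, and $J$ for the regular centralizer.

In an endoscopic datum, $\kappa$ is a character of $\mathbb X$, which we may take of finite order. The roots of $H$ are those with $\kappa(\alpha^\vee)=1$. The stabilizer of $\kappa$ in $W\rtimes\mathrm{Out}$ has the form $W_H\rtimes\pi_0(\kappa)$. The torsor $\rho_\kappa$ has a finite structure group $\Theta\subset\pi_0(\kappa)$, and it defines the forms $G$ and $H$.

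The base $S_G$ consists of pairs $(a,\tilde\infty)$. Here $a\in H^0(X,\mathfrak c_D)$ is anisotropic and $\tilde\infty$ is a regular element of $\mathfrak t\otimes D_\infty$ above $a(\infty)$. The fibre $M_a$ classifies Higgs bundles with invariant $a$, and $P_a$ classifies $J_a$-torsors. We let $S_H$ be the open part of the base for $H$ where $\tilde\infty$ is $G$-regular.

For $s\in S_G$, pull the cameral cover back to the torsor defining $G$ and normalize it. Let $\phi:C\to X_{k(s)}$ be the component through $\tilde\infty$. It is the splitting cover of the generic fibre of $J_a$, and is Galois with group $W_s\subset W\rtimes\mathrm{Out}$. It carries an invariant section $y$ of $\mathfrak t\otimes\phi^*D$ lifting $a$. Anisotropy means $\mathfrak t^{W_s}=0$.

Assume $\deg D>2g-2$. We use the following facts from [N]. They are written there in large characteristic, and hold with the same proofs in characteristic zero.

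- **(F1)** Conditions (A1)–(A3) hold. The Kostant section identifies $P$ with the regular locus, and $\mathbb X$ acts by modifications at $\infty$ [N, §§4.3, 4.14, 4.16, 5.5, 6.1].
- **(F2)** $\dim S_G=\frac12|\Phi|\deg D+\ell(1-g+\deg D)$ and $d=\frac12|\Phi|\deg D+\ell(g-1)$ [N, §4.13].
- **(F3)** Pullback to $C$ gives an isogeny from $A_s$ to the neutral component of $(\mathbb X\otimes\operatorname{Jac}C)^{W_s}$ [N, §4.8].
- **(F4)** $S_H\to S_G$ is a closed immersion, and its image is open and closed in $(S_G)_\kappa$ [N, §6.3].

**Lemma 4.1.** *Condition (A4) holds.*

*Proof.* This is the classical argument for equigeneric families of curves (compare [DH]). Let $K$ be an algebraic closure of $k(s)$. A derivation $\partial\in\operatorname{Der}_k(K)$ extends uniquely to a derivation of $K(C)$ that kills $k(X)$. This extension commutes with $W_s$.

Near a point of $C$ with ramification index $n$, write $u^n=x-x_0$. Here $u$ is a uniformizer, $x_0\in K$, and $x\in k(X)$ is an étale coordinate. Then $\partial u=-\partial x_0/(nu^{n-1})$. So the poles of $\partial y$ are bounded by the ramification divisor, that is,
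$$\partial y\in H^0(X_K,\mathcal E\otimes D\otimes\omega_X^{-1}),\qquad\mathcal E=(\mathfrak t\otimes\phi_*\omega_C)^{W_s}.$$
If $\partial y=0$, then $\partial$ kills the coordinates of $a$, so $\partial=0$. Thus $\dim\overline{\{s\}}$ is at most the dimension of this space of sections.

The bundle $\mathcal E$ has rank $\ell$. We have $h^0(\mathcal E)=\dim A_s$ by (F3), and $h^1(\mathcal E)=\dim\mathfrak t^{W_s}=0$. Also $h^1(\mathcal E\otimes D\otimes\omega_X^{-1})=0$, by Serre duality on $C$. Riemann–Roch and (F2) give
$$\dim\overline{\{s\}}\le\dim A_s+\ell(\deg D+2-2g)=\dim S_G-\delta_s .\qquad∎$$

*Proof of Theorem A.* By (F4), we may shrink $S_G$ so that $(S_G)_\kappa=S_H$. By (F2), $S_H$ has pure codimension $r$. Regard $M_H$ as proper over $S_G$.

At a point of $S_H$, the pair $(C,W_s)$ is the same for $G$ and $H$. By (F3) the two abelian varieties are isogenous, so they have isomorphic motives. By Theorem 3.1(3), $h(M_G)_\kappa$ and $h(M_H)_1\otimes\mathbb L^r$ are isomorphic near the generic points of $S_H$.

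Extend this isomorphism and its inverse over $S_G$. By Theorem 3.1(2), both composites differ from the identity by a nilpotent. So the extension is an isomorphism.

The groups $G$ and $\hat G$ have the same base and the same covers $C$, and their lattices are isogenous $W_s$-modules. The same argument applies to them. ∎

## 5. Virtual motives: proof of Theorem B

Let $\mathbf K(V)$ be the Grothendieck ring of constructible motives on $V$, tensored with $\mathbb Q$. By continuity and localization, an identity in $\mathbf K(V)$ can be checked at each point of $V$. Write $[V]$ for the class of $h_c(V)$, and $\int_V$ for direct image with compact supports. A stack has the same motive as its coarse space, so we now use the coarse spaces of $M_a$ and $P_a$.

### 5.1. Isotypic parts and torsors

Let a commutative algebraic group $Q$ act on $V$. By (N2), the kernel of $\Lambda[Q(\bar k)]\to\Lambda[\pi_0(Q_{\bar k})]$ acts on $h_c(V_{\bar k})$ by nilpotents. So the idempotent of a character $\kappa$ of $\pi_0$ lifts uniquely to the image of $\Lambda[Q(\bar k)]$. If $\kappa$ is Galois invariant, we obtain a summand $h_c(V)_\kappa$ over $k$, with class $[V]_\kappa$.

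By uniqueness, this summand can be computed with any subgroup that surjects onto $\pi_0$. One example is the finite group $Q[N]$ for suitable $N$. For a Hitchin fibre, another is the image of $\mathbb X$. Hence $h_c(M_a)_\kappa$ is the fibre of $h(M)_\kappa$ at $a$.

The next lemma is a motivic form of Lang's theorem.

**Lemma 5.1.** *Let a connected algebraic group $Q$ act on $E$ with finite stabilizers, transitively on each geometric component. Then $h_c(E)\cong h_c(Q)\otimes h(\pi_0E)$. The isomorphism can be chosen equivariant for a given finite group scheme acting on $E$ and commuting with $Q$.*

*Proof.* Choose a finite reduced subscheme $E'\subset E$ that meets every component and is stable under the finite group. Pull back along $Q\times E'\to E$, and then take the trace along $E'\to\pi_0E$.

To see that this map is invertible, we may assume $k=\bar k$ and $E=Q/\Gamma$ with $\Gamma$ finite. The map is then the inclusion $h_c(Q)^\Gamma\to h_c(Q)$ followed by a sum of $n>0$ translations. By (N2), $\Gamma$ acts trivially and this sum is $n$ plus a nilpotent. ∎

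Thus the class of a connected group is invariant under isogeny and multiplicative in extensions. Also, for a torsor $E$ under any commutative algebraic group $Q$,
$$[E]_\kappa=[Q^0]\,\langle E,\kappa\rangle. \tag{2}$$
Here $\langle E,\kappa\rangle$ is the rank one Artin motive obtained by pushing $E$ out along $\kappa$.

### 5.2. The pseudo-finite formulation

We restate the definitions of [DL, FLW] in terms of Artin motives, that is, constructible sheaves with finite monodromy. Take a pseudo-finite field $K\supset k$, a generator $\sigma$ of its Galois group, and a point of $V(K)$. A $\mathbb Q$-combination of Artin motives on $V$ then has a trace of $\sigma$ at that point. Every element of a finite Galois group over a residue field of $V$ arises in this way. So these traces determine the combination.

The class $\chi_{\rm Psf}$ of a definable subset of $V$ is $\int_V$ of the combination whose trace is its characteristic function.

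In [FLW], groups and cocycles depend on parameters. We may argue at one point of the parameter space and take its residue field as $k$. All the objects are then defined over $k$, and $\chi_{\rm Psf}(V)=\iota[V]$ for a variety $V$. Here $\iota$ is the idempotent Artin class whose trace is $1$ if the parameters are admissible in $K$, and $0$ otherwise.

The motivic value of $\kappa$ on a torsor $E$ [FLW, §2.12] is $\iota\langle E,\kappa\rangle^{\pm1}$. The sign convention does not matter, since $\kappa$ and $\kappa^{-1}$ have the same endoscopic groups. With this notation, [FLW, Definition 4.4.1] reads
$$\chi_{\rm Psf}(M_a,\kappa)=\frac{\iota}{|\pi_0(P_a)|}\sum_E[M_a^E]\,\langle E,\kappa\rangle^{-1}.$$
The sum runs over $P_a$-torsors that represent $H^1(K,\pi_0(P_a))$ for admissible $K$, and $M_a^E$ is the twist of $M_a$ by $E$.

The group $P_a(\bar k)$ modulo torsion is uniquely divisible. So $E$ comes from a torsor $E'$ under some $\Gamma=P_a[N]$. Then $M_a^E=(M_a\times E')/\Gamma$, and $\Gamma\cap P_a^0$ acts trivially on $h_c(M_a)$ by (N2). Therefore
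$$[M_a^E]=\sum_\psi[M_a]_\psi\langle E,\psi\rangle,$$
where $\psi$ runs over the characters of $\pi_0(P_a)$. Orthogonality of characters, checked on traces, now gives
$$\chi_{\rm Psf}(M_a,\kappa)=\iota\,[M_a]_\kappa .$$
So Theorem A implies Theorem B when $\deg D>2g-2$.

### 5.3. Small degrees

The map $\mathbf K(k)\to\mathbf K(k((z)))$ is injective, because the nearby motive functor [Ay] gives a left inverse. So we may extend scalars to $k((z))$. By Hensel's lemma there is then a rational point $v\neq\infty$, close to $\infty$, where $C$ is split and $a$ is regular semisimple.

Replace $D$ by $D(2nv)$ with $n$ large, and let $a'$ be the image of $a$. Only the integrality condition at $v$ changes. The Iwasawa decomposition at $v$ gives a $P_{a'}$-equivariant constructible map $M_{a'}\to M_a$. Up to finite automorphism groups, its geometric fibres are
$$\{u\in N(F_v)/N(O_v):\ u^{-1}(t^{2n}y)u\in\mathfrak g(O_v)\}.$$
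Here $N$ is a maximal unipotent subgroup and $t$ is a uniformizer of the local field $F_v$. Solving root by root shows that this is an affine space of dimension $n|\Phi|$ (compare [KL]).

Hence $[M_{a'}]_\kappa=\mathbb L^{n|\Phi|}[M_a]_\kappa$, and likewise for $H$ and $\hat G$. Since $r$ increases by $n(|\Phi|-|\Phi_H|)$, Theorem B follows for every $D$. ∎

## 6. Orbital integrals: proof of Theorem C

Motivic integrals take values in $\mathbf K(k)$ with all $\mathbb L^n-1$ inverted [FLW, §2.9], and Theorem C is an identity in this ring. Classes of tori and of quasi-split reductive groups are invertible there. If one prefers to clear denominators, each $\mathbb L^n-1$ is the class of a torus over the parameter sets of [FLW], and can be absorbed into $A$.

### 6.1. A finite-dimensional formula

Put $O=k[[t]]$ and $F=k((t))$. We may assume that $a_H$ is integral, since otherwise both sides vanish. We regard $G(O)$ and similar sets as schemes or ind-schemes over $k$.

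The centralizer of every $x\in\chi^{-1}(a)$ is canonically the torus $T=J_{a}|_F$. The same torus and the same form $\omega_T$ are used for $H$. By Steinberg's theorem, the elements conjugating $\varepsilon(a)$ to $x$ form a torsor $E_x$ under the loop group $T(F)$.

The component group of $T(F)$ is the group of inertia coinvariants of $X_*(T)$, and $\kappa$ is a character of it. Put $\langle x,\kappa\rangle=\langle E_x,\kappa\rangle$. Its trace is the Tate–Nakayama pairing of $\kappa$ with the invariant of $x$. So, omitting the factor $\iota$, the definition in [FLW] is
$$O_a^\kappa=\int_Z\langle x,\kappa\rangle\,|\omega_G/\omega_T|,\qquad Z=\mathfrak g(O)\cap\chi^{-1}(a),\qquad\operatorname{vol}G(O)=1 .$$

Let $G_1$ and $J_1$ be the first congruence subgroups of $G(O)$ and $J_a(O)$. Let $T_1$ be the pro-unipotent radical of $T(F)$. The stabilizer $U_x$ of $x\in Z$ in $G_1$ satisfies $J_1\subset U_x\subset T_1$.

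By Hensel's lemma, there is an $n$ such that points of $Z$ that agree modulo $t^n$ are $G_1$-conjugate. So $\bar Z=Z/G_1$ is a constructible set over $k$, by the theorems of Greenberg and Rosenlicht. Unipotent groups have trivial Galois cohomology, so $\bar Z(k')=Z(k')/G_1(k')$ for every field $k'\supset k$.

The orbit of $x$ has volume $\operatorname{vol}(G_1)/\operatorname{vol}(U_x)$ by change of variables, and $\operatorname{vol}(G_1)=[G]^{-1}$. Apply Fubini's theorem [CL] to each rational conjugacy class and sum. This gives
$$I^G:=\operatorname{vol}(T_1)\,O_a^\kappa=[G]^{-1}\int_{\bar Z}\langle x,\kappa\rangle\,\mathbb L^{\dim T_1/U_x}. \tag{3}$$
Define $I^H$ in the same way, with the trivial character. The factor $\operatorname{vol}(T_1)$ is a power of $\mathbb L$ common to both groups.

### 6.2. The product formula

Return to the global setting, with $a\in S_H(k)$. Let $T$ be the generic fibre of $J_a$. Let $\Sigma$ be a nonempty finite set of closed points outside which $a$ is regular semisimple. For $v\in\Sigma$, define $I_v^G$ and $I_v^H$ by the right side of (3). The local objects are viewed over $k$ by Weil restriction from the residue field $k_v$.

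**Lemma 6.1.** *There is a connected commutative group $A$, depending only on $T$ and $\Sigma$, such that*
$$[M_{G,a}]_\kappa=[A]\prod_{v\in\Sigma}I_v^G,\qquad[M_{H,a}]_1=[A]\prod_{v\in\Sigma}I_v^H .$$

*Proof.* For a family $U$ of subgroups $J_{v,1}\subset U_v\subset T_{v,1}$, consider the group with geometric points
$$P^U=T(\bar k(X))\backslash T(\mathbb A)\Big/\prod_{v\notin\Sigma}T(O_v)\prod_{v\in\Sigma}U_v .$$
The group $P'=P^{J_1}$ is algebraic, since it classifies $J_a$-torsors trivialized along $\Sigma$. The other groups are quotients of it. Let $A$ be the neutral component of $P^{T_1}$.

By anisotropy, the everywhere bounded elements of $T(\bar k(X))$ form a finite group. The groups $T_{v,1}$ are torsion free. So the kernel of $P^U\to P^{T_1}$ is $\prod T_{v,1}/U_v$.

Let $M'$ classify Higgs bundles in $M_{G,a}$ together with a trivialization along $\Sigma$. We compute $[M']_\kappa$, for the action of $P'$, in two ways.

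First, $G_\Sigma=\prod_v\operatorname{Res}_{k_v/k}G_v$ acts on $M'$ with finite stabilizers and quotient $M_{G,a}$. Choose a finite subgroup $\Gamma\subset P'$ meeting all components. Lemma 5.1, applied over each point of $M_{G,a}/\Gamma$, gives
$$[M']_\kappa=[G_\Sigma]\,[M_{G,a}]_\kappa .$$

Second, restriction to the formal discs gives a constructible map $M'\to\prod_v\bar Z_v$. By Steinberg's theorem, every geometric point of $M'$ is generically isomorphic to the Kostant Higgs bundle. It is therefore given by an adele $(g_v)$ with $g_v^{-1}\varepsilon(a)g_v$ integral. For $v\notin\Sigma$, this forces $g_v\in T(F_v)G(O_v)$.

It follows that the fibre over $(x_v)$ is the $P^U$-torsor induced from $\prod E_{x_v}$, where $U_v=U_{x_v}$. The global character $\kappa$ restricts to the local ones, since all come from the same character of $X_*(T)$. By (2), the $\kappa$-part of the fibre has class
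$$[A]\prod_v\langle x_v,\kappa\rangle\,\mathbb L^{\dim T_{v,1}/U_{x_v}} .$$
Integrate over $\prod\bar Z_v$ and divide by $[G_\Sigma]$. The proof for $H$ is the same. ∎

### 6.3. Places of rank one

On $\mathfrak c_H$ the discriminants satisfy $\mathfrak D_G=\pm\mathfrak D_H\mathfrak R^2$, and the divisor of $\mathfrak D_H\mathfrak R$ is reduced [N, §1.10]. Put $r_v=\operatorname{val}_v\mathfrak R$.

**Lemma 6.2.** *If $\operatorname{val}_v(\mathfrak D_H\mathfrak R)=1$, then $I_v^H$ is invertible and $I_v^G=\mathbb L^{r_v\deg v}I_v^H$.*

*Proof.* Suppose first that $k_v=k$. Let $x\in Z$ have stabilizer $C_x$ in $G(O)$. Suppose that $C_x$ contains $T_1$ and that $\kappa$ is trivial on it. The $G$-orbit of $x$ in $\bar Z$ is $G/(C_x/U_x)$. By (2) and (N2), its class is $[G]/[C_x^0/U_x]$. So its contribution to (3) is
$$\langle x,\kappa\rangle\,/\,[C_x^0/T_1].$$

Exactly one pair of roots $\pm\alpha$ vanishes modulo $t$. By Hensel's lemma, the geometric $G(O)$-orbits in $Z$ are those for a twisted Levi subgroup of semisimple rank one. In its Lie algebra, the Kostant element has the form
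$$x=z+\begin{pmatrix}0&ut^{1+r_v}\\1&0\end{pmatrix},$$
with $z$ central and $u$ a unit. Its stabilizer is $J_a(O)$. This group maps trivially to $P_a$, so $\kappa$ is trivial on it.

If $r_v=0$, this is the only orbit, and $C_x^0$ is the neutral component of $T(F)$. The same holds for $H$. So $I_v^G=I_v^H$, and this is the inverse of the class of a torus.

If $r_v=1$, the torus $T$ is unramified. Let $\bar T$ be its special fibre. Then $I_v^H=1/[\bar T]$. For $G$ there is exactly one more orbit, that of
$$x'=z+\begin{pmatrix}0&ut\\t&0\end{pmatrix}.$$
We have $C_{x'}/T_1=\bar T$ and $C_x/T_1=\ker\alpha$. Let $\xi$ be the quadratic character attached to $\sqrt u$. Then $[\bar T]=(\mathbb L-\xi)[(\ker\alpha)^0]$.

The two matrices are conjugate by an element of $\mathrm{GL}_2(F)$ of determinant $t$. So $E_{x'}$ comes from the class of $t$ modulo norms from $F(\sqrt u)$. This is trivial if $\xi=1$. Otherwise it gives the cocycle sending the nontrivial Galois element to $\alpha^\vee$. In that case $\kappa(\alpha^\vee)=\kappa(-\alpha^\vee)\neq1$, so $\kappa(\alpha^\vee)=-1$. In both cases $\langle x',\kappa\rangle=\xi$, and therefore
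$$I_v^G/I_v^H=(\mathbb L-\xi)+\xi=\mathbb L .$$

For general $k_v$, the geometric orbits are products of these, with one factor for each embedding of $k_v$ in $\bar k$. The case $r_v=0$ is unchanged. If $r_v=1$, the ratio $I_v^G/I_v^H$ is a polynomial in $\mathbb L$ with Artin coefficients. Its trace at $\sigma$ is a product over the cycles of $\sigma$ on the embeddings. A cycle of length $n$ contributes $\mathbb L^n-\xi(\sigma^n)+\xi(\sigma^n)$. So the ratio is $\mathbb L^{\deg v}$. ∎

### 6.4. End of the proof

Take the local data of Theorem C. Let $\Theta$ be the image of the Galois group of $k$ in $\pi_0(\kappa)$.

**Step 1: we may assume $\mathbb X^{W_H\rtimes\Theta}=0$.** Passing to the derived group of $G$ multiplies both sides by the same unit, by Lemma 5.1. So assume that $G$ is semisimple.

Suppose there is a nonzero invariant cocharacter. Conjugate the datum by $W$ to make it dominant. It is then defined over $k$. It gives a proper parabolic subgroup $LN$ such that $H$ is endoscopic for $L$. Let $a_L$ be the image of $a_H$ in $\mathfrak c_L$.

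Over $F$ we have $\chi^{-1}(a)=G\times^{LN}(\chi_L^{-1}(a_L)+\mathfrak n)$. Since $G/LN$ is proper, $Z$ is a piecewise trivial fibration over $(G/LN)(O)$ with fibre $Z_L+\mathfrak n(O)$. Conjugation identifies $N$ with $x+\mathfrak n$, with Jacobian $\det(\operatorname{ad}x\,|\,\mathfrak n)$.

The two Kostant elements are $G(F)$-conjugate. To see this, add to $\varepsilon_L(a_L)$ the simple root vectors that are not in $\mathfrak l$. The result is conjugate to $\varepsilon_L(a_L)$ under $N$, and to $\varepsilon(a)$ by Kostant's theorem.

Change of variables now gives the usual descent formula $O^\kappa_a=\mathbb L^{r'}O^{L,\kappa}_{a_L}$, where $r'$ is the valuation of the Jacobian. This $r'$ is also the difference of the exponents $r(a_H)$ for $G$ and $L$. Induction on $\dim G$ completes the reduction.

**Step 2: we may replace $a_H$ by any close enough $a_H'$.** Write $a_H'=\chi_H(\varepsilon_H(a_H)+z)$ with $z\in\operatorname{Lie}T(F)$ small. Then $x\mapsto x+z$ is an equivariant isomorphism $\chi^{-1}(a)\to\chi^{-1}(a')$.

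For small $z$, the lattices $\operatorname{Lie}J_a(O)$ and $\operatorname{Lie}J_{a'}(O)$ coincide and contain $z$. So the isomorphism preserves integrality in both directions. It sends $\varepsilon(a)$ to a point close to $\varepsilon(a')$, and hence conjugate to it. The same holds for $H$. So neither integral changes (compare [N, §3.5]).

**Step 3: a curve.** Let $\Theta$ act on $\mathbb P=\mathbb P(k[\Theta]^{3})$. The action is free outside codimension two. By Hilbert 90, the free part of $\mathbb P/\Theta$ has distinct rational points $v_0$ and $\infty$ whose fibres are the given torsor and the trivial torsor.

Let $X$ be a general complete intersection curve of large degree through these two points. It is smooth and lies in the free part. Its inverse image in $\mathbb P$ is a complete intersection, hence a geometrically connected $\Theta$-torsor. This torsor extends $G$ and $H$ over $X$.

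**Step 4: a global invariant.** Take $D$ of large degree. Consider the sections of $\mathfrak c_{H,D}$ that are close to $a_H$ at $v_0$, and whose value at $\infty$ is the image of a fixed $G$-regular element of $\mathfrak t$. They form an affine space over $k$, which surjects onto the $1$-jets at every other point. By Bertini's theorem, a general $k$-point of this space satisfies $\operatorname{val}_v(\mathfrak D_H\mathfrak R)\le1$ for all $v\ne v_0$.

Such a point $s$ is anisotropic. Indeed, its monodromy group $W_s$ surjects onto $\Theta$. For $\alpha\in\Phi_H$, the section $\alpha(y)$ has $\deg D\cdot\deg\phi$ zeros on $C$. At most $\operatorname{val}_{v_0}(\mathfrak D_H)\deg\phi$ of them lie above $v_0$. So there is another zero, and there the inertia group is generated by the reflection $s_\alpha$. Hence $W_s=W_H\rtimes\Theta$, which has no invariants by Step 1.

**Step 5: conclusion.** Let $\Sigma$ consist of $v_0$ and the zeros of $\mathfrak D_H\mathfrak R$. Theorem A at $s$ and Lemma 6.1 give
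$$[A]\prod_{v\in\Sigma}I_v^G=\mathbb L^r\,[A]\prod_{v\in\Sigma}I_v^H .$$
We have $r=\sum_vr_v\deg v$. By Lemma 6.2, all the factors with $v\neq v_0$ cancel. By (3) and Step 2, what remains is
$$[A]\,O_a^\kappa=[A]\,\mathbb L^{r(a_H)}\,O_{a_H}^{\rm stab}.\qquad∎$$
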